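\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\nl}[1]{[\![#1]\!]}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Breathers of non-integrable gKdV equations]{Breathers of non-integrable generalized KdV equations and the persistence of mKdV breathers}
\author{Claude}
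\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct \emph{breathers} for generalized Korteweg-de Vries equations that are not integrable. These are exponentially localized solutions which are periodic in time in a moving frame and are not traveling waves. Smooth nonlinearities having a breather turn out to be dense, in the $C^\infty$ topology, among all focusing nonlinearities, and they accumulate at every power $u^p$. We also prove that each breather of the modified KdV equation, whatever its velocity, survives any small smooth perturbation of the cubic nonlinearity, once a small correction supported at arbitrarily low amplitudes is added. The main ingredient is the use of the nonlinearity as a control: one function of one variable cancels the radiation in all the time harmonics simultaneously.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

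Our object of study is the generalized Korteweg-de Vries (gKdV) equation on the real line,
\be\label{gKdV}
u_t+(u_{xx}+f(u))_x=0,
\ee
where $u=u(t,x)$ is real. By a \emph{nonlinearity} we always mean a real function $f\in C^\infty(\R)$ with $f(0)=f'(0)=0$. We refer to Kato \cite{Kato} and Kenig-Ponce-Vega \cite{KPV} for the Cauchy problem. The equation is completely integrable when $f$ is a polynomial of degree at most three, which covers the KdV, modified KdV (mKdV) and Gardner equations. The last two have localized solutions that oscillate forever \cite{W,PG}.

\begin{defn}\label{Def}
Given $\al,\bt>0$, put
\[
\theta:=\al(x+\delta t),\quad X:=x+\ga t,\qquad \delta:=\al^2-3\bt^2,\quad \ga:=3\al^2-\bt^2 .
\]
A \emph{breather} with parameters $(\al,\bt)$ is a solution $u=U(\theta,X)$ of \eqref{gKdV} whose profile $U$ is smooth, $2\pi$-periodic and not constant in $\theta$, and decays exponentially in $X$ with all its derivatives. It is \emph{non-integrable} if $f$ does not agree on the range of $u$ with a polynomial of degree at most three.
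\end{defn}

A breather has velocity $-\ga$, is not a traveling wave, and satisfies
\be\label{period}
u(t+T,x-\ga T)=u(t,x),\qquad T:=\frac{\pi}{\al(\al^2+\bt^2)} .
\ee
The model case is Wadati's solution \cite{W} for $f(u)=u^3$, with profile
\be\label{B}
B:=2\sqrt2\,(\al\partial_\theta+\partial_X)\arctan\Big(\frac\bt\al\,\frac{\sin\theta}{\cosh\bt X}\Big).
\ee
Alejo and Mu\~noz proved that \eqref{B} is stable in $H^2$ \cite{AM1} and then, by means of complex solitons and B\"acklund transformations, in $H^1$ \cite{AM2}. Stability in $H^s$, $s>-\frac12$, follows from the work of Koch-Tataru \cite{KT}, and Chen-Liu \cite{CL} described the role of breathers in the asymptotics of generic decaying data.

All these results concern the integrable equation, and it is natural to ask whether breathers are a privilege of integrability. There is a good reason to think so. Every time harmonic of $u$ resonates with the continuous spectrum of the Airy operator, so a localized solution must satisfy infinitely many non-radiation conditions. To our knowledge, no non-integrable breather of \eqref{gKdV} was known. The purpose of this paper is to show that they exist, and for a dense set of focusing nonlinearities.

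For a nonlinearity $f_0$, let
\[
\bar f_0(a):=\frac1\pi\int_0^{2\pi}f_0(a\cos\theta)\cos\theta\,d\theta .
\]
We say that $f_0$ is \emph{focusing} if $\int_0^a\bar f_0>0$ for some $a>0$. This holds, for instance, if $f_0'''(0)>0$, or if $f_0=u^p$ with $p\geq3$ odd. An \emph{envelope} with parameter $\bt>0$ is a positive even solution of
\be\label{env}
3(A''-\bt^2A)+\bar f_0(A)=0,\qquad A(\pm\infty)=0 .
\ee
Every focusing nonlinearity has envelopes, see Lemma \ref{Lenv}.

\begin{thm}\label{T1}
Let $f_0$ be a nonlinearity with an envelope $A$ of parameter $\bt$, and let $J\subset(0,A(0))$ be a compact interval with nonempty interior. For every sufficiently large $\al$ there is $g_\al\in C^\infty(\R)$, supported in $J$, such that \eqref{gKdV} with $f=f_0+g_\al$ has a breather $u$ with parameters $(\al,\bt)$. Moreover,
\be\label{T1g}
\|g_\al\|_{C^k}\le C_k\al^{-k}\quad\hbox{for every }k\geq 0,
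\ee
\be\label{T1u}
|u(t,x)-A(X)\cos\theta|\le C\al^{-1}e^{-\bt|X|/2}\quad\hbox{for all }(t,x)\in\R^2 .
\ee
If $f_0$ is odd, the same holds with an odd $g_\al$ supported in $J\cup(-J)$.
\end{thm}

No smallness is imposed on $A$, and $f_0$ need not be close to an integrable nonlinearity. One can take, for example, $f=u^5$ outside an arbitrarily short interval.

\begin{cor}\label{C1}
Let $k\geq1$ and $\epsilon>0$.
\begin{enumerate}
\item Assume that $f_0$ is focusing, or that $f_0=u^p$ for an integer $p\ge2$. There is a compactly supported nonlinearity $g$, with $\|g\|_{C^k}\le\epsilon$, such that $f_0+g$ has a non-integrable breather.
\item Let $p\geq5$ be odd. There is an odd nonlinearity $g$, with $\|g\|_{C^k}\le \epsilon$, such that $u^p+g$ has infinitely many non-integrable breathers, with different amplitudes.
\end{enumerate}
\end{cor}

A breather neither disperses nor splits into traveling waves. Thus, for a dense set of focusing nonlinearities, not every solution resolves into solitons and radiation. Also, no argument that is stable under $C^\infty$-small changes of $f$ can exclude breathers for the quartic or the critical gKdV equation.

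The breathers of Theorem \ref{T1} move rapidly to the left. Our second theorem covers all velocities. It is a stability result for \eqref{B} in which one perturbs the equation instead of the data.

\begin{thm}\label{T2}
Let $\al,\bt,y_*>0$ and $I:=[-\|B\|_\infty-1,\|B\|_\infty+1]$. There are $\epsilon_0,A_0,b>0$ with the following property. If $h$ is a nonlinearity and $\epsilon:=\|h\|_{C^{14}(I)}\le\epsilon_0$, then there is $g\in C_c^\infty(0,y_*)$ such that \eqref{gKdV} with $f=u^3+h+g$ has a breather with parameters $(\al,\bt)$, whose profile $U$ satisfies
\be\label{T2e}
\|\cosh(bX)(U-B)\|_{H^{11}}+\|g\|_{C^9}\le A_0\epsilon .
\ee
If $h\to0$ in $C^\infty(I)$, then $g\to0$ in $C^\infty(\R)$.
\end{thm}

The choice $h=\epsilon u^5$ gives non-integrable breathers of every velocity. For $\bt^2=3\al^2$ they are exactly periodic in time, and for $\bt^2>3\al^2$ they travel to the right, as solitons do.

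Let us compare these statements with earlier work. Mu\~noz and Ponce \cite{MP} found classes of nonlinearities for which \eqref{gKdV} has no time-periodic localized solutions, or no small ones. For general $f$, Martel and Merle \cite{MM} proved that localized solutions close to a soliton are solitons. In the other direction, the computations of Haight, Roudenko, Son and Yang \cite{HRSY} show breather-like behavior in non-integrable cases, and support the conjecture that KdV-type equations with a symmetric potential have breathers. Theorem \ref{T1} proves exact existence for a dense set of odd focusing nonlinearities.

The corresponding question for Klein-Gordon equations has a long history. Birnir-McKean-Weinstein \cite{BMW} and Denzler \cite{D} showed that the family of sine-Gordon breathers is destroyed by essentially every nontrivial analytic perturbation. Small breathers are generically obstructed by exponentially small radiation, see Segur-Kruskal \cite{SK} and Gomide-Guardia-Seara-Zeng \cite{GGSZ}. Groves and Schneider \cite{GS} constructed pulses that are localized up to small tails. Exact breathers were obtained in \cite{BCLS} by designing spatially periodic coefficients which remove the resonances. Here the equation is translation invariant and all the resonances are present.

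Our corrections have compact support. We do not decide whether the powers $u^p$, $p\ge 4$, themselves have breathers, nor whether there are non-integrable breathers with $f$ real-analytic. We make no claim about the stability of the new solutions.

The proof rests on the following observation. The radiation in the $n$-th harmonic is the Fourier transform of $f(U)$ at one point $(n,-\la_n)$. If we add $g$ to $f$, the coarea formula expresses the change of this quantity through oscillatory integrals along the level curves of $U$. Only two points of each curve contribute, and the result is essentially a nonharmonic Fourier coefficient of $g$. The frequencies $\la_n$ are separated, so all these coefficients can be prescribed at once. This is the moment method of control theory, in the spirit of Ingham's inequality \cite{I}, applied to integrals of the kind that appear as obstructions in \cite{BMW,D}.

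Two difficulties arise. First, the control $g$ is half a derivative less regular than the radiation it cancels, while the Airy resolvent gains only a third of a derivative. We close this gap by showing that $g(U)$ recovers the missing half derivative near the resonances. Second, the control depends on the unknown $U$. We deal with this by smoothing $U$ at the frequency of each component of $g$, as in paradifferential calculus \cite{Bo,Al}. In the end a Schauder fixed point suffices. For Theorem \ref{T2} we must also control finitely many low harmonics, and for this we use the exponential tails of $B$.

The plan of the paper is the following. Section \ref{S2} derives the radiation conditions, and Section \ref{S3} studies integrals along level curves. Section \ref{S4} contains the main control result. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S5}. Section \ref{S6} deals with the linearization of mKdV around a breather, and Section \ref{S7} with the proof of Theorem \ref{T2}.

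\section{Breather profiles and radiation conditions}\label{S2}

We start with the envelopes.

\begin{lem}\label{Lenv}
A focusing nonlinearity has envelopes. Every envelope satisfies $A'<0$ on $(0,\infty)$, and all its derivatives are $O(e^{-b|X|})$ for each $b<\bt$.
\end{lem}

\begin{proof}
Let $q(a):=\frac{2}{3a^2}\int_0^a\bar f_0$, so that $q(0+)=0$ and $\sup q>0$. By Sard's theorem, $q$ has a regular value $\bt^2\in(0,\sup q)$. At the first positive root $a_0$ of $q=\bt^2$ we have $q'(a_0)>0$. The solution of the ODE in \eqref{env} with $A(0)=a_0$, $A'(0)=0$ satisfies
\[
(A')^2=A^2(\bt^2-q(A)),\qquad A''(0)<0,
\]
and hence decreases to zero. Every envelope satisfies this first integral, which gives the decay. An envelope with a second critical point would be symmetric about two points, hence periodic, which is impossible.
\end{proof}

We work on the cylinder $\T\times\R$, where $\T=\R/2\pi\Z$, and write $z=(\theta,X)$. In these variables $\partial_x$ and $\partial_t$ become
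\[
D:=\al\partial_\theta+\partial_X,\qquad D_t:=\al\delta\,\partial_\theta+\ga\,\partial_X,
\]
and the profile equation is
\be\label{prof}
(D_t+D^3)U+Df(U)=0 .
\ee
Fix $b\in(0,\bt)$, with $b^2<-\ga$ if $\ga<0$. Let $E^s$ be the Hilbert space of real \emph{even} functions, $F(-z)=F(z)$, with norm
\[
\|F\|_s^2:=\sum_\pm\|e^{\pm bX}F\|^2_{H^s(\T\times\R)},
\]
and let $E^\infty:=\bigcap_sE^s$. We have $E^{10}\subset C^8$, and weak convergence in $E^{10}$ implies uniform convergence. We use the standard estimates \cite[Ch.~13]{Ta}, valid for $s>1$ and $H(0)=0$,
\be\label{Moser}
\begin{aligned}
\|V_1V_2\|_{H^s}&\le C\big(\|V_1\|_{H^s}\|V_2\|_\infty+\|V_1\|_\infty\|V_2\|_{H^s}\big),\\
\|H(V)\|_{H^s}&\le C(\|V\|_{H^s})\,\|H\|_{C^{\lfloor s\rfloor+2}} .
\end{aligned}
\ee
In particular, $U\mapsto f(U)$ is smooth on $E^s$ and bounded on bounded sets.

For $F\in E^0$, the Fourier transform
\[
\widehat F(n,\eta):=\iint F\,e^{-in\theta-i\eta X}\,dz
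\]
is holomorphic in $|\ima\eta|<b$, even in $(n,\eta)$, and real for real $\eta$. With $\Lambda:=(1+n^2+|\eta|^2)^{1/2}$, set
\[
\nl{\mathsf F}_s^2:=\sum_{n}\int_{\ima\eta=\pm b}\Lambda^{2s}|\mathsf F(n,\eta)|^2\,|d\eta|,
\qquad\hbox{so that}\qquad\|F\|_s\simeq\nl{\widehat F}_s .
\]

Write $\xi:=n\al+\eta$. The symbol of $D$ is $i\xi$, and that of $D_t+D^3$ is $-iP_n(\xi)$, where
\[
P_n(\xi):=\xi^3-\ga\xi+2n\al(\al^2+\bt^2).
\]
Thus \eqref{prof} reads $\widehat U=m\,\widehat{f(U)}$, with $m(n,\eta):=\xi/P_n(\xi)$. Since $m$ is even, \emph{we only consider frequencies with $n\geq1$, or with $n=0$ and $\re\eta\le0$.}

We have $P_1(\xi)=(\xi+2\al)((\xi-\al)^2+\bt^2)$. More generally, for $n\geq1$,
\be\label{Pn}
P_n(\xi)=(\xi+k_n)\big((\xi-\tfrac12k_n)^2+d_n^2\big),\qquad d_n^2=\tfrac34k_n^2-\ga\ge\bt^2,
\ee
where $k_n\geq2\al$ is the increasing sequence defined by $k_n^3-\ga k_n=2n\al(\al^2+\bt^2)$. For $n=0$ we have $m=(\eta^2-\ga)^{-1}$, and we put $k_0:=\sqrt\ga$ if $\ga\geq0$.

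Let $\mathcal R$ consist of the integers $n\ge1$, together with $0$ if $\ga\geq0$. The poles of $m$ in the strip $|\ima\eta|\le b$ are the points $(n,-\la_n)$, $n\in\mathcal R$, where
\[
\la_n:=n\al+k_n,\qquad \la_{n+1}-\la_n\geq\al .
\]
We define the \emph{radiation} of $F$ in the $n$-th harmonic by
\[
\rho_n(F):=\widehat F(n,-\la_n)=\iint F\,e^{i\zeta_n\cdot z}\,dz\in\R,\qquad \zeta_n:=(-n,\la_n).
\]
If $\rho_n(F)=0$ for all $n\in\mathcal R$, then $m\widehat F$ is holomorphic in the strip. (When $\ga=0$, the zero of $\widehat F(0,\cdot)$ at the origin is double, by evenness.) By the Paley-Wiener theorem, $m\widehat F$ is then the transform of a function $\G F\in E^0$, and $\|\G F\|_s\simeq\nl{m\widehat F}_s$. Consequently, $U\in E^\infty$ solves \eqref{prof} if and only if
\be\label{system}
\rho_n(f(U))=0\quad\hbox{for all }n\in\mathcal R,\qquad U=\G f(U).
\ee

We will control the harmonics $n\geq n_0$ in two situations, treated in parallel.

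\smallskip
\noindent{\bf Case I} (Theorem \ref{T1}). Here $\bt$ and $b=\bt/2$ are fixed, $n_0=0$, and $\al$ is large. All constants are independent of $\al$.

\smallskip
\noindent{\bf Case II} (Theorem \ref{T2}). Here $\al,\bt,b$ are fixed and $n_0\geq2$ is large.

\smallskip
\noindent In both cases $\la_*:=\la_{n_0}$ is a large parameter. For real sequences $c=(c_n)_{n\geq n_0}$, let $\ell^s$ be the space with norm $|c|_s^2:=\sum\la_n^{2s}c_n^2$, and write $\rho(F):=(\rho_n(F))_{n\geq n_0}$. Cauchy's formula for $e^{-(\eta+\la_n)^2}\widehat F(n,\eta)$ on the boundary of the strip, followed by the Cauchy-Schwarz inequality, gives
\be\label{trace}
|\rho(F)|_s\le C_s\|F\|_s,\qquad s\geq0 .
\ee

Fix $\kappa\in(0,\frac12)$, to be chosen in Section \ref{S3}, and define the \emph{resonant zone}
\[
Z:=\{(n,\eta):\ n\geq n_0,\ |\re\eta+\la_n|\le\kappa\la_n\}.
\]
On $Z$ we have $\Lambda\simeq\la_n$. Finally, let $\G_0:E^s\to E^{s+2}$ be the Fourier multiplier with symbol
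\[
m_0(n,\eta):=\frac{{\bf 1}_{|n|=1}}{3(\eta^2+\bt^2)} .
\]

\begin{lem}\label{Lm}
On the lines $\ima\eta=\pm b$ we have
\be\label{m1}
|m|\le C\la_n^{-1/3}\langle\re\eta+\la_n\rangle^{-1}\ \hbox{ in }Z,\qquad |m|\le C\Lambda^{-1}\ \hbox{ outside }Z .
\ee
In particular, $|m|\le C\Lambda^{-1/3}$. In Case II the constant may depend on $n_0$. In Case I we also have
\be\label{m2}
|m-m_0|\le C\min\big(\al^{-1},\,\al^{-2/3}\Lambda^{-1/3}\big).
\ee
\end{lem}

\begin{proof}
The equation for $k_n$ gives $k_n\geq2.1\al$ for $n\geq2$. Since $\ga\le3\al^2$, it follows that $d_n\geq k_n/4$. Together with $d_n\geq\bt>b$, this shows that the quadratic factor in \eqref{Pn} has modulus $\gtrsim(|\xi|+k_n)^2$. As $\xi+k_n=\eta+\la_n$, we get
\be\label{m3}
|m|\le\frac{C}{k_n|\eta+\la_n|}
\ee
for $n\geq2$. In Case I this also holds for $n=0$, $\re\eta\le0$. Now use the following three facts: $k_n\gtrsim\al^{2/3}\la_n^{1/3}$, $k_n\gtrsim\al$, and $|\eta+\la_n|\gtrsim\Lambda+\al$ outside $Z$. They give \eqref{m1} and \eqref{m2} for these values of $n$.

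In Case II, the finitely many remaining harmonics satisfy $|m|\le C\Lambda^{-2}$. In Case I only $n=1$ remains. Then $\la_1=3\al$ and
\[
m-m_0=\frac{2\eta}{3(\eta+\la_1)(\eta^2+\bt^2)} .
\]
This is $O(\al^{-1}|\eta+\la_1|^{-1})$ in $Z$ and $O(\al^{-1}\Lambda^{-1})$ outside $Z$, while $|m_0|\le C\Lambda^{-2}$.
\end{proof}

\section{Oscillatory integrals along level curves}\label{S3}

Our reference profile $W$ and reference direction $\mathsf e$ are
\[
W:=A(X)\cos\theta,\quad \mathsf e:=(0,1)\quad\hbox{in Case I},\qquad W:=B,\quad \mathsf e:=(-1,\al)\quad\hbox{in Case II}.
\]
We first record some properties of $B$. From \eqref{B},
\[
B=R_0\cos(\theta+\phi(X)),\qquad \phi(X):=\arctan\Big(\frac\bt\al\tanh\bt X\Big),
\]
where
\[
R_0:=\frac{2\sqrt2\,\al\bt\,(\al^2\cosh^2\bt X+\bt^2\sinh^2\bt X)^{1/2}}{\al^2\cosh^2\bt X+\bt^2\sin^2\theta}.
\]
We have $R_0\simeq e^{-\bt|X|}$, $|DR_0|\lesssim R_0$ and $D(\theta+\phi)\geq\al$. Hence there is $c_0>0$ such that
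\be\label{nodal}
|B|\le c_0e^{-\bt|X|}\quad\Longrightarrow\quad|DB|\geq c_0e^{-\bt|X|}.
\ee
Moreover, for some $C_\infty>0$ and $\phi_\infty:=\arctan(\bt/\al)$,
\be\label{tail}
e^{\bt X}B\to C_\infty\cos(\theta+\phi_\infty)\quad\hbox{as }X\to+\infty,\ \hbox{with all derivatives}.
\ee

\begin{lem}\label{Lgeo}
Let $y\in(0,A(0))$ in Case I, and let $y>0$ be small enough in Case II. Then $\{W=y\}$ is a closed curve in $(-\pi,\pi)\times\R$ on which $\nabla W\neq0$. On this curve, $z\mapsto\mathsf e\cdot z$ has exactly two critical points, both nondegenerate. In Case II its maximum $\tau(y)$ tends to $+\infty$ as $y\to0$.
\end{lem}

\begin{proof}
In Case I the critical points are given by $\theta=0$, $A(X)=y$. There $\partial_XW\ne0$ and $\partial_\theta^2W\neq0$.

In Case II the level set is a compact subset of $\{|\theta+\phi|<\pi/2\}$, and the critical points are the zeros of $DB$. By \eqref{nodal}, they have $|X|$ large when $y$ is small. The limiting profile in \eqref{tail} satisfies
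\[
D\big(e^{-\bt X}\cos(\theta+\phi_\infty)\big)=-\sqrt{\al^2+\bt^2}\,e^{-\bt X}\sin(\theta+2\phi_\infty).
\]
By the implicit function theorem, for $X$ large the set $\{DB=0,\ B>0\}$ is therefore a graph $\theta=\Theta(X)$, with $\Theta\to-2\phi_\infty$ and $\Theta'\to0$. Along this graph $D^2B<0$, and $B$ has negative derivative and tends to zero. By evenness there are exactly two critical points. They are nondegenerate, and $\nabla B\neq0$ on the whole level set. Each component of that set contains at least two critical points, so there is only one component.
\end{proof}

We now fix an interval $J$ and a function $\chi\in C_c^\infty(\operatorname{int}J)$ with $\int\chi=1$. In Case I, $J$ is the interval of Theorem \ref{T1} and $\chi$ is arbitrary.

In Case II we have $|\tau'|=|\mathsf e|/|\nabla B|\neq0$, the gradient being taken at the maximum point. We choose a compact interval $J\subset(0,y_*)$, in the range of Lemma \ref{Lgeo}, such that $\tau(J)$ has length greater than $2\pi$. We take $\chi:=\chi_0(\tau)|\tau'|$, where $\chi_0$ is a mollification of the normalized indicator function of an interval of length $2\pi$. Then
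\be\label{chi}
\int\chi(y)\cos(j\tau(y))\,dy=\delta_{j0},\qquad j\in\Z .
\ee

Let $\ve_0>0$ be small and let $C_0$ be a large multiple of $1+\|W\|_{10}$. A smooth even function $V$ is \emph{admissible} if
\[
\|V-W\|_{C^2}\le\ve_0,\qquad\|V\|_{C^8}\le C_0 .
\]
Let $\mathcal C$ be the convex cone of vectors making an angle at most $\ve_0$ with $\mathsf e$. The geometric conclusions of Lemma \ref{Lgeo} are stable, so they hold for $V$ admissible, $y\in J$, and $\zeta\in\mathcal C$ in place of $\mathsf e$. The two critical points are $\pm z(y,\zeta)$, where $z(y,\zeta)$ is the maximum point. Let $X(y,\zeta)$ be its second coordinate and let $\varkappa>0$ be the curvature of the level curve there. Define
\[
\Phi(y,\zeta):=\zeta\cdot z(y,\zeta),\qquad a(y,\zeta):=\frac{2}{|\nabla V(z(y,\zeta))|}\Big(\frac{2\pi\zeta_2}{|\zeta|\varkappa}\Big)^{1/2}.
\]
The functions $z$, $a$ and $1/a$ are homogeneous of degree zero in $\zeta$, and uniformly bounded in $C^3(J)$.

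We choose $\kappa$ so small that, for $\la_*$ large and $n>n'\geq n_0$,
\be\label{cone}
\zeta_n-(0,\mu)\in\mathcal C\quad\hbox{if }|\mu|\le\kappa\la_n,\qquad\hbox{and}\qquad\zeta_n-\zeta_{n'}\in\mathcal C .
\ee
This is possible in Case I because $\la_n\geq\al n$ and $\la_n-\la_{n'}\geq\al(n-n')$. In Case II it is possible because $k_{n+1}-k_n\to0$.

\begin{lem}\label{Losc}
Let $V$ be admissible and $\zeta\in\mathcal C$, $|\zeta|\geq1$.
\begin{enumerate}
\item For $g\in L^2$ supported in $J$ and $|\nu|\le b$,
\be\label{sp}
\begin{aligned}
\iint g(V)e^{i\zeta\cdot z+\nu X}dz={}&\frac1{2\sqrt{\zeta_2}}\sum_\pm\int g\,a\,e^{\pm(i\Phi-i\pi/4+\nu X(y,\zeta))}dy\\
&+O(\zeta_2^{-3/2}\|g\|_{L^2}).
\end{aligned}
\ee
\item Let $\zeta'\in\mathcal C$ and $w\in C_c^2(\operatorname{int}J)$. Then
\be\label{nsp}
\Big|\int w\,e^{i(\Phi(y,\zeta)\pm\Phi(y,\zeta'))}dy\Big|\le\frac{C\|w\|_{C^2}}{|\zeta\pm\zeta'|^2},
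\ee
provided, for the minus sign, that $\zeta-\zeta'$ or $\zeta'-\zeta$ belongs to $\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}
By the coarea formula, the left side of \eqref{sp} equals
\[
\int g(y)\int_{\{V=y\}}e^{i\zeta\cdot z+\nu X}\frac{d\ell}{|\nabla V|}\,dy .
\]
Apply the stationary phase formula \cite[Theorem 7.7.5]{Ho} to the inner integral. The $C^8$ bound on $V$ makes the error uniform.

For (2), note that $\zeta$ is parallel to $\nabla V$ at $z(y,\zeta)$ and that $\nabla V\cdot\partial_yz=1$. Hence $|\zeta\cdot\partial_yz|=|\zeta|/|\nabla V|$. For $\ve_0$ small it follows that $\zeta''\cdot\partial_yz(y,\zeta)$ has a fixed sign, and modulus $\gtrsim|\zeta''|$, for all $\zeta,\zeta''\in\mathcal C$. Since $\nabla_\zeta\Phi=z$, we also have
\be\label{diff}
\Phi(y,\zeta)-\Phi(y,\zeta')=\int_0^1(\zeta-\zeta')\cdot z\big(y,\zeta'+t(\zeta-\zeta')\big)\,dt .
\ee
So for either sign the phase in \eqref{nsp} has first derivative $\gtrsim|\zeta\pm\zeta'|$ in modulus, and its derivatives up to order three are $O(|\zeta\pm\zeta'|)$. Two integrations by parts finish the proof.
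\end{proof}

\section{Cancellation of the radiation}\label{S4}

The next result is the core of the paper. It says that the radiation can be prescribed by a function of one variable, and that the effect of this function on the profile is both small and smoothing.

\begin{prop}\label{Main}
There is $\ve_1>0$ such that the following holds if $\la_*$ is large enough. For each $U\in E^{10}$ with $\|U-W\|_{10}\le\ve_1$ there is a linear map $r\mapsto g=g[U,r]$, from $\ell^{10}$ to the $C^8$ functions supported in $J$, with these properties.
\begin{enumerate}
\item $\rho(g(U))=r$.
\item If $s\geq10$, $U\in E^s$ and $r\in\ell^s$, then
\be\label{resp}
\nl{m\,\widehat{g(U)}}_{s+1/6}\le C\la_*^{-1/12}|r|_s,
\ee
\be\label{gCk}
\|g\|_{C^k}\le C\la_*^{k+1-s}|r|_s\qquad\hbox{for }k+1<s .
\ee
The constant depends on $s$, $k$ and a bound for $\|U\|_s$. In Case II it may also depend on $n_0$.
\item If $U_j\rightharpoonup U$ in $E^{10}$ and $r^j\rightharpoonup r$ in $\ell^{10}$, then $g[U_j,r^j]\to g[U,r]$ uniformly.
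\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1. The controls.} For dyadic $L$, let
\[
I_L:=\{n\geq n_0:\ L\le\la_n<2L\}.
\]
This set has at most $CL$ elements, and it is empty unless $L>\la_*/2$. Let $U_L$ be the image of $U$ under the Fourier multiplier $\varphi(n/L,\eta/L)$, where $\varphi\in C_c^\infty(\R^2)$ is real, even, and equal to $1$ near the origin. If $\ve_1$ is small and $\la_*$ is large, each $U_L$ with $L>\la_*/2$ is admissible.

For $n\in I_L$ and $n'\geq n_0$, we compute $a$ and $\Phi$ \emph{with $V=U_L$}, and define
\[
\phi_n(y):=\frac{2\chi(y)}{a(y,\zeta_n)}\cos\Big(\Phi(y,\zeta_n)-\frac\pi4\Big),
\]
\[
K_{n'n}:=\int\phi_n(y)\,a(y,\zeta_{n'})\cos\Big(\Phi(y,\zeta_{n'})-\frac\pi4\Big)dy .
\]
The control will have the form
\[
g_c:=\sum_{n\geq n_0}c_n\la_n^{1/2}\phi_n .
\]
With obvious abbreviations,
\[
K_{n'n}=\int\chi\,\frac{a_{n'}}{a_n}\big[\cos(\Phi_n-\Phi_{n'})+\sin(\Phi_n+\Phi_{n'})\big]dy .
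\]
By \eqref{cone} and \eqref{nsp},
\be\label{K1}
|K_{n'n}|\le C|\la_n-\la_{n'}|^{-2}\quad(n\neq n'),\qquad|K_{nn}-1|\le C\la_n^{-2}.
\ee
Let $\omega_j$ be the supremum of $|K_{n'n}-\delta_{n'n}|$ over $n-n'=j$ and over $U$. We claim that, for $\ve_1$ small and $\la_*$ large,
\be\label{K2}
\sum_{j\in\Z}\omega_j\le\frac16 .
\ee
In Case I, \eqref{K1} gives $\omega_j\le C\al^{-2}\langle j\rangle^{-2}$, which suffices. In Case II it gives $\omega_j\le C\langle j\rangle^{-2}$. Fix $j=n-n'$, and let $n_0\to\infty$ and $\ve_1\to0$. Then $\zeta_n-\zeta_{n'}\to j\mathsf e$ and $U_L\to B$ in $C^2$. Hence $a_{n'}/a_n\to1$ and, by \eqref{diff}, $\Phi_n-\Phi_{n'}\to j\tau$ uniformly on $J$. The sine term tends to zero by \eqref{nsp}. So \eqref{chi} shows that $\omega_j\to0$, and \eqref{K2} follows by dominated convergence.

\medskip
\noindent{\bf Step 2. Estimates for one block.} Let $s\geq10$ and $U\in E^s$. Let $c$ be supported in $I_L$, and put $F_c:=g_c(U_L)$. The functions $F_c$ and $g_c(U)$ are supported in a fixed compact set, so the weights play no role.

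The derivatives of order $i\geq1$ of $U_L$, $\nabla U_L$ and $\nabla^2U_L$ are $O(L^{i-1})$. This property is preserved by composition and by the implicit function theorem, as one sees from the rescaling $w\mapsto Lw(\cdot/L)$. It therefore holds for $z(\cdot,\zeta_n)$ and $1/a(\cdot,\zeta_n)$. Thus $\|\phi_n\|_{C^j}\le C_jL^j$, and
\be\label{crude}
\|g_c\|_{C^j}+\|F_c\|_j\le C_jL^{j+1}|c|_0\qquad\hbox{for every integer }j\geq0 .
\ee
By \eqref{nsp} we have $|\int\phi_n\phi_{n'}|\le C\langle n-n'\rangle^{-2}$ for $n,n'\in I_L$. With the coarea formula, this gives
\be\label{L2}
\|g_c\|_{L^2}+\|F_c\|_0\le CL^{1/2}|c|_0 .
\ee
Put $\sigma:=1/(12s)$. Using \eqref{crude} with $j$ large, and \eqref{trace}, we obtain
\be\label{far}
\nl{{\bf 1}_{\Lambda>L^{1+\sigma}}\widehat{F_c}}_{s+1}+\big|{\bf 1}_{\la_n>L^{1+\sigma}}\,\rho(F_c)\big|_s\le C|c|_0 .
\ee
Finally,
\[
g_c(U)-F_c=(U-U_L)\int_0^1g_c'\big(U_L+t(U-U_L)\big)dt,
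\]
with $\|U-U_L\|_\infty\le CL^{2-s}$. By \eqref{Moser} and \eqref{crude},
\be\label{rem}
\|g_c(U)-F_c\|_s\le C\big(L^2+L^{2-s}L^{s+4}\big)|c|_0\le CL^6|c|_0 .
\ee

\medskip
\noindent{\bf Step 3. The moment problem.} For general $c$, let $c^L$ be its restriction to $I_L$. By \eqref{crude},
\be\label{gc}
\|g_c\|_{C^k}\le C\sum_LL^{k+1}|c^L|_0\le C\la_*^{k+1-s}|c|_s\qquad(k+1<s).
\ee
So $\mathcal Tc:=\rho(g_c(U))$ is well defined for $c\in\ell^{10}$. We write $\mathcal T=\mathrm{Id}+N^{(s)}+S^{(s)}$, where
\[
N^{(s)}_{n'n}:=\Big(\frac{\la_n}{\la_{n'}}\Big)^{1/2}(K_{n'n}-\delta_{n'n})\,{\bf 1}_{|\log(\la_{n'}/\la_n)|\le1/s}.
\]
By \eqref{K2} and Schur's test, $N^{(s)}$ has norm at most $e/6<\frac12$ on every $\ell^{s'}$ with $1\le s'\le s$. We claim that
\be\label{S}
|S^{(s)}c|_s\le CL^{s-1/3}|c|_0\qquad\hbox{if $c$ is supported in }I_L .
\ee
By \eqref{trace} and \eqref{rem}, we may replace $g_c(U)$ by $F_c$. The rows with $\la_{n'}>3L^{1+\sigma}$ receive nothing from $\mathrm{Id}+N^{(s)}$, and they are bounded by \eqref{far}. In the other rows, \eqref{sp} and \eqref{L2} give
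\[
\rho_{n'}(F_c)=\sum_n\Big(\frac{\la_n}{\la_{n'}}\Big)^{1/2}K_{n'n}c_n+O\big(\la_{n'}^{-3/2}L^{1/2}|c|_0\big).
\]
The error term has $\ell^s$ norm at most $CL^{(1+\sigma)(s-1)+1/2}|c|_0$. The terms of the sum that are not contained in $\mathrm{Id}+N^{(s)}$ have $|\la_n-\la_{n'}|\gtrsim L$. By \eqref{K1} they add up to $O(\la_{n'}^{-1/2}L^{-1}|c|_0)$, which has $\ell^s$ norm at most $CL^{(1+\sigma)s-1}|c|_0$. Both exponents are below $s-\frac13$, and \eqref{S} follows.

Summing over $L$, we find
\[
|S^{(s)}c|_s\le C|c|_{s-1/6}\le C\la_*^{-1/6}|c|_s,
\]
with $C$ independent of $\la_*$. Take $s=10$ and $\la_*$ large. Then $\mathcal T$ is invertible on $\ell^{10}$, with inverse of norm at most $4$. We define
\[
g[U,r]:=g_c,\qquad c:=\mathcal T^{-1}r,
\]
so that (1) holds. For $s>10$ we use the identity
\[
c=(\mathrm{Id}+N^{(s)})^{-1}(r-S^{(s)}c).
\]
It shows that $c\in\ell^{s-1/6}$ implies $c\in\ell^s$, with no further condition on $\la_*$. By induction in steps of $\frac16$,
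\be\label{cs}
|c|_s\le C|r|_s .
\ee
Together with \eqref{gc}, this proves \eqref{gCk}.

\medskip
\noindent{\bf Step 4. The response.} In view of \eqref{cs}, estimate \eqref{resp} follows by summation over $L$ from
\be\label{resp1}
\nl{m\,\widehat{g_c(U)}}_{s+1/6}\le CL^{s-1/12}|c|_0\qquad\hbox{for $c$ supported in }I_L .
\ee
By \eqref{rem} and the bound $|m|\le C\Lambda^{-1/3}$, we may again replace $g_c(U)$ by $F_c$. By \eqref{far}, only the frequencies $\Lambda\le L^{1+\sigma}$ matter. Those outside $Z$ contribute at most
\[
CL^{(1+\sigma)(s-5/6)}L^{1/2}|c|_0\le CL^{s-1/4}|c|_0,
\]
by \eqref{m1} and \eqref{L2}.

In $Z$ we write $\eta=-\la_n+\mu\pm ib$, with $\mu$ real. Fix $\mu$ and a dyadic $L'$, and consider the indices $n\in I_{L'}$ with $|\mu|\le\kappa\la_n$. We evaluate $\widehat{F_c}(n,\eta)$ by \eqref{sp}, with $\zeta=\zeta_n-(0,\mu)$ and $\nu=\pm b$. In the integrals we may insert a cutoff in $C_c^\infty(\operatorname{int}J)$ equal to $1$ on the support of $\chi$. For each sign in \eqref{sp}, $g_c$ is then integrated against a family of functions whose Gram matrix is $O(\langle n-n'\rangle^{-2})$, by \eqref{cone} and \eqref{nsp}. Bessel's inequality and \eqref{L2} give
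\be\label{half}
\sum_{n\in I_{L'},\ |\mu|\le\kappa\la_n}\big|\widehat{F_c}(n,-\la_n+\mu\pm ib)\big|^2\le\frac C{L'}\|g_c\|_{L^2}^2\le C\frac{L}{L'}|c|_0^2,
\ee
uniformly in $\mu$. This is where the half derivative is recovered.

By \eqref{m1}, $|m|\le C(L')^{-1/3}\langle\mu\rangle^{-1}$ at these frequencies, and $\langle\mu\rangle^{-2}$ is integrable. So the harmonics in $I_{L'}$ contribute at most $C(L')^{s-2/3}L^{1/2}|c|_0$. The sum over $L'\le2L^{1+\sigma}$ is at most $CL^{s-1/12}|c|_0$. This proves \eqref{resp1}.

\medskip
\noindent{\bf Step 5. Continuity.} Let $U_j$, $r^j$ be as in (3), and let $c^j$ be the corresponding coefficients. They are bounded in $\ell^{10}$. Let $c$ be the weak limit of a subsequence. For each $L$ we have $(U_j)_L\to U_L$ in $C^\infty$, so each $\phi_n$ converges. The tails in \eqref{gc} are uniformly small, so $g[U_j,r^j]\to g_c$ uniformly along the subsequence. Passing to the limit in (1) gives $\mathcal Tc=r$. This determines $c$, and (3) follows.
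\end{proof}

\section{Breathers of high frequency}\label{S5}

In this section we are in Case I. Equation \eqref{env} says exactly that $W=\G_0f_0(W)$.

\begin{lem}\label{L0}
The operator $\mathcal L_0w:=w-\G_0(f_0'(W)w)$ is invertible on $E^{10}$.
\end{lem}

\begin{proof}
Since $f_0'(W)$ decays and $\G_0$ gains two derivatives, $\mathcal L_0$ is a compact perturbation of the identity. An element of its kernel has the form $p_1(X)\cos\theta+p_2(X)\sin\theta$, with $p_1$ even and $p_2$ odd. Taking the first harmonic of $f_0'(W)w$, we find
\[
3(p_1''-\bt^2p_1)+\bar f_0'(A)p_1=0,\qquad 3(p_2''-\bt^2p_2)+\frac{\bar f_0(A)}{A}p_2=0 .
\]
The decaying solutions of these equations are the multiples of $A'$ and of $A$, respectively. They have the wrong parity, so the kernel is trivial.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Let $\mathcal B$ be the closed ball of center $W$ and radius $\varrho\le\ve_1$ in $E^{10}$. For $U\in\mathcal B$, set
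\[
g_U:=g\big[U,-\rho(f_0(U))\big].
\]
Then $f_0(U)+g_U(U)$ has no radiation, and we can define
\[
\mathcal E(U):=\G\big(f_0(U)+g_U(U)\big)-\G_0f_0(U).
\]
On the lines $\ima\eta=\pm b$,
\be\label{Ehat}
\widehat{\mathcal E(U)}=(m-m_0)\widehat{f_0(U)}+m\,\widehat{g_U(U)} .
\ee
Since $\la_*\simeq\al$, estimates \eqref{trace}, \eqref{m2} and \eqref{resp} give, for $s\geq10$ and $U\in\mathcal B\cap E^s$,
\be\label{Eb}
\|\mathcal E(U)\|_{s+1/6}\le C(s,\|U\|_s)\,\al^{-1/12}.
\ee

By \eqref{system}, we have to solve $U=\G_0f_0(U)+\mathcal E(U)$. This is equivalent to
\be\label{fix}
U=W+\mathcal L_0^{-1}\Big[\G_0\big(f_0(U)-f_0(W)-f_0'(W)(U-W)\big)+\mathcal E(U)\Big].
\ee
The right side lies within $C\varrho^2+C\al^{-1/12}$ of $W$. We fix $\varrho$ small and then take $\al$ large, so that it maps $\mathcal B$ into itself.

This map is weakly continuous. Indeed, suppose that $U_j\rightharpoonup U$. Then $f_0(U_j)\rightharpoonup f_0(U)$. By Proposition \ref{Main}(3), $g_{U_j}(U_j)\to g_U(U)$ uniformly, with supports in a fixed compact set. So $\mathcal E(U_j)$ converges weakly to $\mathcal E(U)$ in $E^0$, and therefore in $E^{10}$, where it is bounded. The ball $\mathcal B$ is convex, and it is compact and metrizable in the weak topology. The Schauder-Tychonoff theorem gives a fixed point $U$. We put $g_\al:=g_U$.

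By \eqref{Eb}, a bound for $\|U\|_s$ implies a bound for $\|U\|_{s+1/6}$. Hence $\|U\|_s\le C_s$ for every $s$, uniformly in $\al$. Now \eqref{gCk}, with $s$ large, shows that $g_\al$ is smooth and satisfies \eqref{T1g}. Thus $U\in E^\infty$ solves \eqref{system} with $f=f_0+g_\al$.

Returning to \eqref{Ehat}, and using \eqref{m2} and \eqref{T1g}, we get $\|\mathcal E(U)\|_{10}\le C/\al$. Then \eqref{fix} yields $\|U-W\|_{10}\le C/\al$. This implies \eqref{T1u}, and it shows that $U$ is not constant in $\theta$.

Assume finally that $f_0$ is odd. We work in the closed subspace of functions with $U(\theta+\pi,X)=-U(\theta,X)$, which contain only odd harmonics. The proof of Proposition \ref{Main} is unchanged if the indices are restricted to odd $n$. We replace the resulting control $g$ by $g^\sharp(y):=\frac12(g(y)-g(-y))$. Then $g^\sharp(U)$ is the projection of $g(U)$ onto the odd harmonics. So it cancels all the radiation and satisfies the same bounds, and the argument above applies.
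\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C1}]
(1) If $f_0=u^p$ with $p$ even, then $\bar f_0=0$, and adding a small positive multiple of $u^3$, cut off away from the origin, makes $f_0$ focusing. The focusing condition is open. After another small compactly supported perturbation, we may therefore assume that $f_0$ is focusing and that $f_0^{(4)}(0)\neq0$. Apply Lemma \ref{Lenv} and Theorem \ref{T1}. The range of the breather contains a neighborhood of $0$, on which $f=f_0$. So the breather is non-integrable.

(2) Suppose that $f_j=u^p+g_1+\dots+g_j$, with each $g_i$ odd and compactly supported, has $j$ breathers with values in $[-a_j,a_j]$. The function $q$ in the proof of Lemma \ref{Lenv} tends to $+\infty$. Hence $f_j$ has an envelope with $A(0)>a_j+1$. Apply Theorem \ref{T1} with $J\subset(a_j,A(0))$ and $\al$ so large that $\|g_{j+1}\|_{C^{k+j}}\le2^{-j-1}\epsilon$ and the new breather has amplitude greater than $a_j+1$. The previous breathers are not affected. The sum $g=\sum g_j$ has the required properties.
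\end{proof}

\section{The linearized mKdV equation around a breather}\label{S6}

From now on we are in Case II. We consider the equation
\be\label{lin}
(D_t+D^3)w+D(3B^2w)=0 .
\ee
The first result says that the breather is nondegenerate as a periodic solution. This is the only place where we use integrability, beyond the formula \eqref{B}.

\begin{lem}\label{Lnd}
If $w\in E^\infty$ solves \eqref{lin}, then $w=0$.
\end{lem}

\begin{proof}
We regard all functions as functions of $(t,x)$. Let $\tau_\pm:=\al\cosh\bt X\pm i\bt\sin\theta$. For $k\in\R$, the squared Jost function
\be\label{Psi}
\Psi_k:=e^{i(kx+k^3t)}\prod_\pm\Big(k^2+2ik\frac{\partial_x\tau_\pm}{\tau_\pm}-(\al^2+\bt^2)\frac{\tau_\mp}{\tau_\pm}\Big)
\ee
solves the adjoint equation
\be\label{adj}
\partial_t\Psi_k+\partial_x^3\Psi_k+3B^2\partial_x\Psi_k=0 .
\ee
This is classical \cite{AKNS,W}, and a verification is given in Appendix \ref{App}. Hence $\mathcal I_k(w):=\int w\Psi_k\,dx$ is independent of time for every decaying solution of the linearized equation.

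Four such solutions are $w_1:=\partial_\theta B$, $w_2:=\partial_xB$, and the derivatives $w_3$, $w_4$ of the breather with respect to $\al$ and $\bt$, at fixed $(t,x)$. We have $\theta=\al X+\Omega t$, with $\Omega=-2\al(\al^2+\bt^2)$. Therefore the functions
\be\label{secular}
w_3-t(\Omega_\al w_1+\ga_\al w_2),\qquad w_4-t(\Omega_\bt w_1+\ga_\bt w_2)
\ee
are periodic in the sense of \eqref{period}, as are $w$, $w_1$ and $w_2$.

The shift in \eqref{period} multiplies $\Psi_k$ by $e^{i(k^3-\ga k)T}$, and this factor differs from $1$ for all but countably many $k$. It follows that $\mathcal I_k$ vanishes, for all $k$, on $w$, $w_1$ and $w_2$. By \eqref{secular}, it then vanishes on $w_3$ and $w_4$ too.

Write $\Psi_k(0,x)=e^{ikx}\sum_{j=0}^4k^ja_j(x)$, where $a_4=1$. By Fourier inversion, the values at $t=0$ of these five functions solve the fourth order ODE
\[
\sum_{j=0}^4(i\partial_x)^j(a_jv)=0 .
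\]
The functions $w_1(0),\dots,w_4(0)$ are linearly independent. Indeed, their leading terms as $x\to+\infty$ span $e^{-\bt x}\cos\al x$, $e^{-\bt x}\sin\al x$, and the products of these with $x$. Hence $w=\sum c_jw_j$ at $t=0$. By the $L^2$ energy estimate for the linearized equation, this holds for all $t$. Since
\[
\Omega_\al\ga_\bt-\Omega_\bt\ga_\al=4\bt(9\al^2+\bt^2)\neq0,
\]
the periodicity of $w$ and \eqref{secular} force $c_3=c_4=0$. Finally, $w_1$ and $w_2$ are odd, while $w$ is even.
\end{proof}

We now show that functions of $B$, supported at low amplitudes, detect every even solution of \eqref{lin} of moderate growth.

\begin{prop}\label{Pdet}
Let $\psi$ be a real even distribution on $\T\times\R$ that solves \eqref{lin}, with $\psi/\cosh(bX)\in H^{-11}$. Assume that $\langle\psi,g(B)\rangle=0$ for all $g\in C_c^\infty(0,y_*)$. Then $\psi=0$.
\end{prop}

\begin{proof}
{\bf Step 1. Asymptotics.} Since $b<\bt$, we have $e^{bX}B^2\psi\in H^{-11}$. Define $\psi^+$ by
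\[
\widehat{\psi^+}=m\,\widehat{3B^2\psi}\quad\hbox{on the line }\ima\eta=b .
\]
By Lemma \ref{Lm}, $e^{bX}\psi^+\in H^{-11+1/3}$. The difference $\psi^\infty:=\psi-\psi^+$ solves $(D_t+D^3)\psi^\infty=0$, and $\psi^\infty/\cosh(bX)\in H^{-11}$. This growth bound excludes the non-real roots of the polynomials $P_n$. Therefore
\[
\psi^\infty=\mathsf p(X)+\re\sum_{n\in\mathcal R,\ \la_n>0}\mathsf d_n\,e^{i(n\theta-\la_nX)},
\]
where the coefficients $\mathsf d_n$ grow at most polynomially. Here $\mathsf p$ is a polynomial of degree $l\le2$, with $l=0$ unless $\ga=0$. (We set $l=0$ if $\mathsf p=0$.)

Let $Q_j:=\T\times[j-1,j+1]$. The decomposition of $\psi$, together with evenness, gives an integer $N$ such that
\be\label{box}
|\langle\psi,\varphi\rangle|\le C\langle j\rangle^l\|\varphi\|_{C^N}\qquad\hbox{for }\varphi\hbox{ supported in }Q_j,\ j\in\Z .
\ee

\medskip
\noindent{\bf Step 2. The nodal lines.} The functions $B^{(j)}:=e^{\bt|j|}B$ are uniformly bounded in $C^\infty(Q_j)$. By \eqref{nodal}, there is $c_1>0$ such that $|DB^{(j)}|\geq c_1$ on $Q_j\cap\{|B^{(j)}|\le c_1\}$. We claim that, for $\varphi$ smooth and supported in this set, and $H\in C_c^\infty(\R)$,
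\be\label{ibp}
|\langle\psi,\varphi H(B^{(j)})\rangle|\le C\langle j\rangle^l\|H\|_{L^1},
\ee
where $C$ depends on finitely many derivatives of $\varphi$.

Let $H_i$ be the $i$-th primitive of $H$, taken from $0$. We have
\[
(D_t+D^3+3B^2D)\Big[\frac{\varphi\,H_3(B^{(j)})}{(DB^{(j)})^3}\Big]=\varphi H(B^{(j)})+\sum_{i=1}^3\varphi_iH_i(B^{(j)}),
\]
with smooth functions $\varphi_i$ supported in the same set. By \eqref{lin}, $\psi$ annihilates the left side. After $N+1$ iterations, only primitives of order $i\geq N+1$ remain. These satisfy $\|H_i\|_{C^N([-c_1,c_1])}\le C\|H\|_{L^1}$, so \eqref{ibp} follows from \eqref{box}.

\medskip
\noindent{\bf Step 3. The tails.} Fix a real $G\in C_c^\infty(0,\infty)$ and put $g_R(y):=G(e^{\bt R}y)$. For $R$ large, $\langle\psi,g_R(B)\rangle=0$. Let $\vartheta\in C^\infty(\R)$ vanish on $(-\infty,0]$ and equal $1$ on $[1,\infty)$. For $M$ large and $R>M+2$, we split $g_R(B)$ by means of the cutoff $\vartheta(|X|-R+M)$.

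We decompose the inner part with a partition of unity subordinate to the sets $Q_j$, $|j|\le R-M+2$. On $Q_j$ we have $g_R(B)=H(B^{(j)})$, where $H(y)=G(e^{\bt(R-|j|)}y)$. This function is supported in $(0,c_1/2)$, and $\|H\|_{L^1}\le Ce^{-\bt(R-|j|)}$. By \eqref{ibp}, the inner part contributes $O(R^le^{-\bt M})$, with a constant independent of $M$ and $R$.

The outer part has two components, which contribute equally by evenness. After the translation $X\mapsto X+R$, the right component converges in $C_c^\infty$ as $R\to\infty$, by \eqref{tail}, to
\[
\Xi_M:=\vartheta(X+M)\,\Xi,\qquad\Xi:=G\big(C_\infty e^{-\bt X}\cos(\theta+\phi_\infty)\big).
\]
The contribution of $\psi^+$ tends to zero. We conclude that, for fixed $M$ and $R\to\infty$,
\be\label{ap}
\iint\mathsf p(X+R)\,\Xi_M+\re\sum_n\mathsf d_nI_{n,M}\,e^{-i\la_nR}=O(R^le^{-\bt M})+o(R^l),
\ee
where
\[
I_{n,M}:=\iint e^{i(n\theta-\la_nX)}\,\Xi_M\,dz .
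\]
The series converges absolutely, because $\Xi_M$ is smooth and compactly supported.

As $M\to\infty$, we have $\Xi_M\to\Xi$ in $L^1$. Change variables from $X$ to the argument $y$ of $G$. With $\nu:=-i\la_n/\bt$, this gives
\[
\lim_{M\to\infty}|I_{n,M}|=\frac1\bt\Big|\int G(y)y^{-\nu-1}dy\Big|\,\Big|\int_{-\pi/2}^{\pi/2}e^{in\theta}\cos^\nu\theta\,d\theta\Big| .
\]
By Cauchy's beta integral, the last integral equals
\[
\frac{\pi\,\Gamma(1+\nu)}{2^\nu\,\Gamma\big(1+\frac{\nu+n}2\big)\Gamma\big(1+\frac{\nu-n}2\big)} .
\]
It is nonzero, since $\nu$ is purely imaginary and nonzero. Similarly, $\iint\Xi=\frac\pi\bt\int G(y)\,dy/y$.

If $l\geq1$, divide \eqref{ap} by $R^l$, let $R\to\infty$, and then let $M\to\infty$. For a positive $G$, this shows that the leading coefficient of $\mathsf p$ vanishes, a contradiction. So $l=0$, and the left side of \eqref{ap} is almost periodic in $R$, with distinct frequencies $0,\pm\la_n$. Taking its Bohr coefficients, we find
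\[
\Big|\mathsf p\iint\Xi_M\Big|+|\mathsf d_nI_{n,M}|\le Ce^{-\bt M}.
\]
For given $n$, choose $G\geq0$ concentrated near $y=1$, so that its two integrals above are nonzero, and let $M\to\infty$. We obtain $\mathsf p=0$ and $\mathsf d_n=0$.

\medskip
\noindent{\bf Step 4. Conclusion.} We have shown that $\psi=\psi^+$. By evenness, $e^{\pm bX}\psi\in H^{-11+1/3}$. The identity $\widehat\psi=m\,\widehat{3B^2\psi}$ can now be iterated, and each iteration gains a third of a derivative. So $\psi\in E^\infty$, and Lemma \ref{Lnd} gives $\psi=0$.
\end{proof}

\section{Persistence of mKdV breathers}\label{S7}

We fix $n_0$ so large that Proposition \ref{Main} applies. Let $\mathcal R_0:=\{n\in\mathcal R:n<n_0\}$, and let $d$ be its cardinality. For $n\in\mathcal R_0$, choose $\Upsilon_n\in E^\infty$ containing only the harmonics $\pm n$, with $\rho_n(\Upsilon_n)=1$.

For $\|U-B\|_{10}\le\ve_1$ and $F\in E^{10}$, set
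\[
\mathcal S_UF:=F+g[U,-\rho(F)](U).
\]
This function has no radiation in the harmonics $n\geq n_0$. We can therefore define
\[
\M_UF:=\Big(\G\Big[\mathcal S_UF-\sum_{n\in\mathcal R_0}\rho_n(\mathcal S_UF)\Upsilon_n\Big],\ \big(\rho_n(\mathcal S_UF)\big)_{n\in\mathcal R_0}\Big).
\]
The operator $\M_U$ is linear. By Lemma \ref{Lm}, \eqref{trace} and Proposition \ref{Main}, for $s\geq10$,
\be\label{Mb}
\|\M_UF\|_{E^{s+1/6}\times\R^d}\le C(s,\|U\|_s)\|F\|_s .
\ee

\begin{lem}\label{LM}
As $U\to B$ in $E^{11}$, we have $\M_U\to\M_B$ in the norm of operators from $E^{11}$ to $E^{11}\times\R^d$.
\end{lem}

\begin{proof}
Let $U_j\to B$ and let $F_j$ be bounded in $E^{11}$. We may assume that $F_j$ converges weakly. By Proposition \ref{Main}(3), $\mathcal S_{U_j}F_j-\mathcal S_BF_j\to0$ uniformly, with supports in a fixed compact set. So $(\M_{U_j}-\M_B)F_j\to0$ in $E^0\times\R^d$. This sequence is bounded in $E^{11+1/6}\times\R^d$ by \eqref{Mb}, and we conclude by interpolation.
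\end{proof}

\begin{lem}\label{LA}
There is a finite-dimensional subspace $\mathcal V\subset C_c^\infty(0,y_*)$ such that
\[
\mathcal A(w,g_0):=(w,0)-\M_B\big(3B^2w+g_0(B)\big)
\]
has a bounded right inverse $\mathcal A^{-1}:E^{11}\times\R^d\to E^{11}\times\mathcal V$.
\end{lem}

\begin{proof}
Multiplication by $B^2$ is compact from $E^{11}$ to $E^{11-1/6}$. By \eqref{Mb}, $\mathcal A(\cdot,0)$ is therefore a compact perturbation of the inclusion $E^{11}\to E^{11}\times\R^d$. So its range is closed and has finite codimension. It suffices to show that a continuous functional $(\mathfrak l,\mathfrak a)$ on $E^{11}\times\R^d$ is zero if it annihilates $\mathcal A(w,g_0)$ for all $w\in E^{11}$ and $g_0\in C_c^\infty(0,y_*)$.

Define a functional $\psi$ on $E^{11}$ by
\[
\langle\psi,F\rangle:=\langle(\mathfrak l,\mathfrak a),\M_BF\rangle .
\]
We identify it with a real even distribution such that $\psi/\cosh(bX)\in H^{-11}$. The hypothesis reads
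\be\label{ann}
\mathfrak l(w)=\langle\psi,3B^2w\rangle,\qquad\langle\psi,g_0(B)\rangle=0 .
\ee
Let $\varphi\in C_c^\infty(\T\times\R)$ be odd, and put $F:=-(D_t+D^3)\varphi$. Then $\widehat F=iP_n\widehat\varphi$. So $F$ has no radiation, and $\M_BF=(D\varphi,0)$. By \eqref{ann},
\[
\langle\psi,(D_t+D^3+3B^2D)\varphi\rangle=0 .
\]
For even $\varphi$ this holds by parity. Thus $\psi$ solves \eqref{lin}, and Proposition \ref{Pdet} gives $\psi=0$. Then $\mathfrak l=0$ by \eqref{ann}. Finally, $\mathfrak a_n=\langle\psi,\Upsilon_n\rangle=0$ for every $n\in\mathcal R_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
We may assume that $\epsilon>0$. For $(w,g_0)$ in the closed ball of radius $\varrho$ of $E^{11}\times\mathcal V$, put
\[
U:=B+w,\qquad F:=U^3-B^3+h(U)+g_0(U),\qquad F_1:=3B^2w+g_0(B).
\]
Consider the map
\[
(w,g_0)\longmapsto\mathcal A^{-1}\big(\M_UF-\M_BF_1\big).
\]
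By \eqref{Moser}, $\|F-F_1\|_{11}\le C(\epsilon+\varrho^2)$ and $\|F_1\|_{11}\le C\varrho$. By \eqref{Mb} and Lemma \ref{LM}, the image has norm at most $C\epsilon+o(\varrho)$ as $\varrho\to0$. So the ball is mapped into itself if $\varrho=2C\epsilon$ and $\epsilon_0$ is small. The map is weakly continuous, by Proposition \ref{Main}(3), as in Section \ref{S5}. Hence it has a fixed point.

Applying $\mathcal A$ to the fixed point equation, we obtain $\M_UF=(w,0)$. Let
\[
g:=g_0+g[U,-\rho(F)],\qquad f(u):=u^3+h(u)+g(u).
\]
Then $\mathcal S_UF=f(U)-B^3$. This function has no radiation in any harmonic, and $w=\G(f(U)-B^3)$. Since $B$ solves \eqref{system} for the cubic nonlinearity, $U$ solves \eqref{system} for $f$. Estimate \eqref{T2e} follows from the size of the ball and \eqref{gCk}. For $\epsilon_0$ small it shows that $U$ is not constant in $\theta$.

It remains to prove smoothness. If $U\in E^s$, then $F\in E^s$, and \eqref{Mb} gives $U\in E^{s+1/6}$. So $U\in E^\infty$, and $g$ is smooth by \eqref{gCk}. The same argument bounds $g$ in every $C^k$ when $h$ is bounded in $C^\infty(I)$. Interpolation with \eqref{T2e} gives the last assertion.
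\end{proof}

\appendix

\section{The squared Jost functions}\label{App}

We verify \eqref{adj}. By \eqref{B}, we have $B=i\sqrt2\,v$, where $v:=\partial_x\log(\tau_-/\tau_+)$. Let
\[
\kappa_{1,2}:=\tfrac12(\bt\pm i\al),\qquad\vartheta_j:=\kappa_jx-4\kappa_j^3t,\qquad\varphi_j^\pm:=e^{\vartheta_j}\pm ie^{-\vartheta_j}.
\]
Then $\vartheta_1+\vartheta_2=\bt X$ and $\vartheta_1-\vartheta_2=i\theta$. The Wronskian in $x$ is $\operatorname{Wr}(\varphi_1^\pm,\varphi_2^\pm)=-2i\tau_\pm$. Put $p:=ik/2$ and $\omega:=(\al^2+\bt^2)/4$, and define
\[
\psi_\pm:=\frac{\operatorname{Wr}(\varphi_1^\pm,\varphi_2^\pm,e^{px-4p^3t})}{\operatorname{Wr}(\varphi_1^\pm,\varphi_2^\pm)}=e^{px-4p^3t}\,\frac{p^2\tau_\pm-p\,\partial_x\tau_\pm+\omega\tau_\mp}{\tau_\pm}.
\]
Then $\Psi_k=16\psi_+\psi_-$. By the Darboux-Crum theorem \cite{MS}, applied to the zero solution of KdV,
\[
\partial_x^2\psi_\pm=(q_\pm+p^2)\psi_\pm,\qquad\partial_t\psi_\pm=(2q_\pm-4p^2)\partial_x\psi_\pm-(\partial_xq_\pm)\psi_\pm,
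\]
where $q_\pm=-2\partial_x^2\log\tau_\pm$. The elementary identity
\[
\tau_\mp\partial_x^2\tau_\pm-\partial_x\tau_+\,\partial_x\tau_-=\omega(\tau_\mp^2-\tau_\pm^2)
\]
gives $\partial_x\psi_\pm=\pm v\psi_\pm+p\psi_\mp$, and consequently $q_\pm=v^2\pm v_x$.

Now put $\Pi:=\psi_+\psi_-$, $\Sigma:=\psi_+^2+\psi_-^2$ and $\Delta:=\psi_+^2-\psi_-^2$. We find
\[
\Pi_x=p\Sigma,\qquad\Sigma_x=2v\Delta+4p\Pi,\qquad\Delta_x=2v\Sigma .
\]
Therefore
\[
\Pi_{xxx}=p\big[(4v^2+4p^2)\Sigma+2v_x\Delta\big],\qquad\Pi_t=p\big[(2v^2-4p^2)\Sigma-2v_x\Delta\big].
\]
Adding these identities, we get $\Pi_t+\Pi_{xxx}=6v^2\Pi_x=-3B^2\Pi_x$, which is \eqref{adj}.

\begin{thebibliography}{99}

\bibitem{AKNS} M. J. Ablowitz, D. J. Kaup, A. C. Newell and H. Segur, \emph{The inverse scattering transform: Fourier analysis for nonlinear problems}, Stud. Appl. Math. 53 (1974), 249--315.

\bibitem{AM1} M. A. Alejo and C. Mu\~noz, \emph{Nonlinear stability of mKdV breathers}, Comm. Math. Phys. 324 (2013), 233--262.

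\bibitem{AM2} M. A. Alejo and C. Mu\~noz, \emph{Dynamics of complex-valued modified KdV solitons with applications to the stability of breathers}, Anal. PDE 8 (2015), 629--674.

\bibitem{Al} S. Alinhac, \emph{Paracomposition et op\'erateurs paradiff\'erentiels}, Comm. Partial Differential Equations 11 (1986), 87--121.

\bibitem{BMW} B. Birnir, H. P. McKean and A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. 47 (1994), 1043--1051.

\bibitem{BCLS} C. Blank, M. Chirilus-Bruckner, V. Lescarret and G. Schneider, \emph{Breather solutions in periodic media}, Comm. Math. Phys. 302 (2011), 815--841.

\bibitem{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 209--246.

\bibitem{CL} G. Chen and J. Liu, \emph{Soliton resolution for the focusing modified KdV equation}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 38 (2021), 2005--2071.

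\bibitem{D} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. 158 (1993), 397--430.

\bibitem{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, \emph{On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting}, Invent. Math. 240 (2025).

\bibitem{GS} M. D. Groves and G. Schneider, \emph{Modulating pulse solutions for a class of nonlinear wave equations}, Comm. Math. Phys. 219 (2001), 489--522.

\bibitem{HRSY} C. Haight, S. Roudenko, D. Son and K. Yang, \emph{Robustness of mKdV breathers: a numerical perspective}, arXiv:2609.27080.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{I} A. E. Ingham, \emph{Some trigonometrical inequalities with applications to the theory of series}, Math. Z. 41 (1936), 367--379.

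\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg-de Vries equation}, Adv. Math. Suppl. Stud. 8, Academic Press, 1983, 93--128.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg-de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993), 527--620.

\bibitem{KT} H. Koch and D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, arXiv:2008.13352.

\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. 341 (2008), 391--427.

\bibitem{MS} V. B. Matveev and M. A. Salle, \emph{Darboux transformations and solitons}, Springer, 1991.

\bibitem{MP} C. Mu\~noz and G. Ponce, \emph{Breathers and the dynamics of solutions in KdV type equations}, Comm. Math. Phys. 367 (2019), 581--598.

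\bibitem{PG} D. Pelinovsky and R. Grimshaw, \emph{Structural transformation of eigenvalues for a perturbed algebraic soliton potential}, Phys. Lett. A 229 (1997), 165--172.

\bibitem{SK} H. Segur and M. D. Kruskal, \emph{Nonexistence of small-amplitude breather solutions in $\phi^4$ theory}, Phys. Rev. Lett. 58 (1987), 747--750.

\bibitem{Ta} M. E. Taylor, \emph{Partial differential equations III. Nonlinear equations}, 2nd ed., Springer, 2011.

\bibitem{W} M. Wadati, \emph{The modified Korteweg-de Vries equation}, J. Phys. Soc. Japan 34 (1973), 1289--1296.

\end{thebibliography}

\end{document}
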